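\documentclass[a4paper,10pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\A}{\mathbb{A}}\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}\newcommand{\ka}{\mathfrak{k}}\newcommand{\pe}{\mathfrak{p}}
\newcommand{\h}{\mathfrak{h}}\newcommand{\te}{\mathfrak{t}}\newcommand{\e}{\mathfrak{e}}
\newcommand{\bG}{\mathbf{G}}\newcommand{\aG}{\overline{\mathbf{G}}}
\newcommand{\bH}{\mathbf{H}}\newcommand{\bT}{\mathbf{T}}\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\End}{\operatorname{End}}
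\newcommand{\dist}{\operatorname{dist}}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}

\title{The sup-norm problem for lowest $K$-types on quasi-split groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Iwaniec and Sarnak discovered in 1995 that Hecke eigenfunctions on arithmetic surfaces are smaller, by a power of the eigenvalue, than local analysis allows. For automorphic representations with an arbitrary archimedean component, the corresponding problem was recently solved for $\mathrm{GL}_n(\Z)$ by Blomer, Harcos, Maga and Mili\'cevi\'c. We solve it for every semisimple group over $\Q$ that is quasi-split over $\R$. On compact sets, the lowest $K$-type of an automorphic representation satisfies a bound that saves a power of the infinitesimal character, uniformly over the unitary dual. We also obtain two extensions to the other real forms.
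\end{abstract}

\section{Introduction}

\subsection{Large values of automorphic forms and the sup-norm problem}

When $G$ is a semisimple Lie group, $K$ a maximal compact subgroup and $\Gamma$ a lattice, the size of a Maass form on $\Gamma\backslash G/K$ is constrained by the differential equations it satisfies. On a compact set, an $L^2$-normalized form is bounded by the square root of the spectral density at its parameter (Sarnak \cite{Sarnak}). This \emph{local bound} uses nothing about $\Gamma$. The \emph{sup-norm problem} asks for an improvement by a power when $\Gamma$ is a congruence group and the form is a Hecke eigenfunction. One works on compact sets because different phenomena occur in the cusps \cite{BT}.

Iwaniec and Sarnak \cite{IS} solved the problem for $\mathrm{SL}_2(\R)$ by amplification. Blomer and Pohl \cite{BP} treated $\mathrm{Sp}_4$, and Blomer and Maga \cite{BM} treated $\mathrm{PGL}_n$. Marshall \cite{Marshall} obtained a saving for quasi-split groups that are not isogenous to a product of odd special unitary groups, under a balance condition on the spectral parameter.

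These results concern $K$-fixed vectors. Holomorphic modular forms and most cohomological forms generate representations that have none. In a general irreducible $\pi\subset L^2(\Gamma\backslash G)$, the natural substitute is a lowest $K$-type $\tau$. One takes an orthonormal basis $(\phi_i)$ of the corresponding subspace $\pi(\tau)$, and considers
\[ \Phi(x)=\Big(\sum_i|\phi_i(x)|^2\Big)^{1/2}. \]
If $\Lambda$ is the infinitesimal character of $\pi$, the local bound becomes
\begin{equation}\label{local}
\Phi(x)\ll B^{1/2},\qquad B=\dim\tau\cdot\beta(\Lambda),\qquad \beta(\Lambda)=\prod_{\alpha>0}\big(1+|\langle\alpha,\Lambda\rangle|\big).
\end{equation}
The product is over the positive roots of $\g_\C$, and $\beta$ is the usual majorant of the Plancherel density.

\subsection{Varying $K$-types; the work of Blomer, Harcos, Maga and Mili\'cevi\'c}

For holomorphic forms of large weight, \eqref{local} has been improved on compact arithmetic surfaces \cite{DS,RW,KS} and for scalar Siegel forms of degree two \cite{DK}. Ramacher and Wakatsuki \cite{RW} extended Marshall's argument to other $K$-types on compact quotients. Their saving is measured against the local bound for a single elliptic operator, which is larger than \eqref{local} in higher rank.

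Blomer, Harcos, Maga and Mili\'cevi\'c took up the problem for $K$-types of growing dimension, first for $\mathrm{SL}_2(\C)$ \cite{BHMM1}. In 2026 they proved that $\Phi\ll B^{1/2-\delta}$ for all cuspidal representations on $\mathrm{GL}_n(\Z)\backslash\mathrm{GL}_n(\R)$ \cite{BHMM2}. They construct a spectral localizer and estimate generalized spherical functions through an integral formula. Their analysis uses the fact that the relevant discrete series are built from those of $\mathrm{SL}_2(\R)$.

\subsection{Contents of this paper}

Our main result, Theorem \ref{main}, applies to every connected semisimple $\Q$-group that is quasi-split over $\R$. It states that for Hecke eigenforms of any fixed level, one has on compact sets
\begin{equation}\label{goal}
\Phi(x)\ll B^{1/2}(1+|\Lambda|)^{-\delta},
\end{equation}
where $\delta>0$ depends only on the group. No regularity, temperedness or balance condition is imposed on $\pi$.

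This contains the general power savings of \cite{BHMM2} and \cite{Marshall}, apart from the value of $\delta$, which we do not compute. It applies to split groups over all number fields and to vector-valued Siegel forms of every degree. For a Siegel cusp eigenform of degree $n$ and scalar weight $k$, it gives $k^{n(n+1)/4-\delta}$. It also covers the groups $\mathrm{SU}(n,n+1)$, which Marshall's theorem excludes even for Maass forms.

In \S\ref{sec:local} we use Vogan's theory to locate $\pi$ by its lowest $K$-type and a continuous parameter, and we build a test function of the right size. In \S\ref{sec:decay} we show that the associated kernel decays away from $K$. We need no formula for spherical functions. We use instead the smoothing effect of repeated convolution of singular measures, an idea that goes back to Ragozin \cite{Ragozin} and Ricci--Stein \cite{RS}.

The amplification in \S\ref{sec:main} follows Marshall's outline, and Lemmas \ref{dioph} and \ref{count} are variants of his Diophantine and counting steps. The new ingredient is Lemma \ref{weights}. It recovers the value of a Hecke eigenfunction from its values on rays that leave the fixed set of an involution in the Bruhat--Tits building. It is related to the propagation of mass along trees in \cite{Lindenstrauss}.

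For groups that are not quasi-split we do not solve the problem in full. In \S\ref{sec:ext} we prove \eqref{goal} for them when the Hecke eigenvalues are tempered, and unconditionally when $\tau$ is large on each simple factor of $K$.

\section{Lowest $K$-types and a test function}\label{sec:local}

\subsection{Notation}

Let $\bG$ be a connected semisimple group over $\Q$ and $G$ the identity component of $\bG(\R)$. Let $K$ be a maximal compact subgroup of $G$, and $\g=\ka\oplus\pe$ the Cartan decomposition. We choose $K$ so that the Cartan involution is defined over a number field (see \cite[\S2.1]{Marshall}); another choice would only translate $\Phi$ on the right. Fix a Cartan subalgebra $\te$ of $\ka$ and a positive system for it.

The letters $C$ and $c$ denote large and small positive constants that depend only on $\bG$ and may change from line to line. Implied constants never depend on $\pi$ or $\tau$.

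The Killing form is positive definite on $\mathfrak s=i\ka\oplus\pe$, and we use it to identify subspaces of $\mathfrak s$ with their duals. The compact adjoint group $U$ with Lie algebra $\ka\oplus i\pe$ acts on $\mathfrak s$. Fix a maximal abelian subspace $\h\subset\mathfrak s$ and a positive system, with Weyl group $W$ and half-sum $\rho$. Infinitesimal characters are elements of $\h_\C/W$. Every $\xi\in\mathfrak s$ is $U$-conjugate to a unique dominant $\xi^+\in\h$. For dominant $Y\in\h$, the function
\[ N_Y(\xi)=\langle\xi^+,Y\rangle=\max_{u\in U}\langle\xi,uY\rangle \]
is convex, $U$-invariant and $|Y|$-Lipschitz.

\subsection{Parameters for unitary representations}\label{subsec:par}

Let $\pi$ be an irreducible unitary representation of $G$. Let $\tau$ be a lowest $K$-type of $\pi$ in Vogan's sense, with highest weight $\mu\in i\te$. It has multiplicity one. Moreover $\pi$ is a Langlands subquotient of a representation $\mathrm{Ind}_{MAN}^G(\sigma\otimes e^{\nu})$, where $\sigma$ is a discrete series representation whose Harish-Chandra parameter is, up to conjugacy, at bounded distance from $\mu$ \cite[\S\S5.3, 6.5, 6.6]{Vogan}. Unitarity forces $\re\nu$ to be bounded \cite[IV.5.2]{BW}. We can therefore represent the infinitesimal character of $\pi$ by an element $\Lambda\in\h_\C$ with
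\begin{equation}\label{vogan}
\re\Lambda=\mu^++O(1).
\end{equation}

The Plancherel measure $d\pi'$ is carried by the representations
\begin{equation}\label{induced}
\pi'=\mathrm{Ind}_{MAN}^G(\sigma\otimes e^{i\nu}),
\end{equation}
where $MAN$ runs through a finite set of cuspidal parabolic subgroups, $\sigma$ through the discrete series of $M$, and $\nu$ through $\mathfrak a$. We may assume that $\mathfrak m$ has a Cartan subalgebra $\te_M\subset\te$. The Harish-Chandra parameter $\lambda\in i\te_M$ of $\sigma$ lies in a fixed lattice, and $O(1)$ representations $\sigma$ share a given $\lambda$. The infinitesimal character of $\pi'$ is $\Lambda'=\lambda+i\nu$, which we transport to $\h_\C$. By Harish-Chandra's explicit formula \cite{HC}, the density of $d\pi'$ with respect to $d\nu$ is $O(\beta(\Lambda'))$.

\subsection{Multiplicities of $K$-types}

\begin{lemma}\label{mult}
Suppose that $\tau$ occurs in the representation \eqref{induced} with multiplicity $m\geq1$. Then
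\begin{enumerate}[(a)]
\item $N_Y(\lambda)\leq N_Y(\mu)+O(|Y|)$ for every dominant $Y$;
\item $m\ll(1+|\lambda^+-\mu^+|)^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Frobenius reciprocity, $m\leq\dim\mathrm{Hom}_{K\cap M^0}(\tau,\sigma)$. The restriction of $\sigma$ to $M^0$ is a sum of $O(1)$ discrete series representations with parameters conjugate to $\lambda$. It suffices to treat one of them, with parameter $\lambda$.

By Blattner's formula \cite{HS}, its $(K\cap M^0)$-types have highest weights $\eta=\lambda+\zeta+O(1)$, where $\zeta$ is a sum of roots of $\mathfrak m$ that are positive on $\lambda$. The multiplicity of such a type is $O((1+|\zeta|)^C)$. Its multiplicity in $\tau$ is at most the total multiplicity of the weights $\xi$ of $\tau$ that project to $\eta$ in $i\te_M$. If $\xi'$ is the $K$-dominant conjugate of $\xi$, then $\xi$ has multiplicity $O((1+|\mu-\xi'|)^C)$, by comparison with a Verma module.

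For such $\zeta,\eta,\xi$ we have
\begin{equation}\label{chain}
N_Y(\lambda)\leq N_Y(\lambda+\zeta),\qquad N_Y(\eta)\leq N_Y(\xi),\qquad N_Y(\xi)\leq N_Y(\mu).
\end{equation}
For the first inequality, pair with the conjugate of $Y$ in a closed chamber of $i\te_M\oplus\mathfrak a$ containing $\lambda$. For the second, note that $\eta$ is the average of $\xi$ under the torus of $U$ with Lie algebra $\te_M\oplus i\mathfrak a$. For the third, $\xi$ lies in the convex hull of the $K$-conjugates of $\mu$. This proves (a).

Now fix a regular $Y$. The argument for the first inequality then gives a gap $\gg|\zeta|$. In the third inequality the gap is $\gg|\mu-\xi'|$. To see this, take the chamber of the centralizer of $\te$ in $\mathfrak s$ that contains a small generic $K$-dominant perturbation of $\xi'$ in $i\te$. Let $Y'$ be the conjugate of $Y$ in this chamber. The chamber is stable under the Cartan involution, so each positive root of $\ka$ is the average of two positive roots of $\g$, possibly equal. Hence
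\[ N_Y(\mu)-N_Y(\xi')\geq\langle\mu-\xi',Y'\rangle\gg|\mu-\xi'|. \]
Adding the inequalities \eqref{chain}, we obtain $|\zeta|+|\mu-\xi'|\ll1+|\lambda^+-\mu^+|$. This bounds polynomially both the number of possible $\xi$ and the multiplicities above, and (b) follows.
\end{proof}

\subsection{Construction of the test function}

Write $P_\tau$ for the projection on the $\tau$-isotypic subspace in any representation, and put $D(\pi')=\min_{w\in W}|w\Lambda'-\Lambda|$.

\begin{proposition}\label{test}
There is a function $f\in C_c^\infty(G)$, invariant under $K$-conjugation and supported in a compact set depending only on $G$, such that $\pi(f)=P_\tau$ and such that, for $\pi'$ as in \eqref{induced} and every $N$,
\[ \pi'(f)=\pi'(f)P_\tau,\qquad \|\pi'(f)\|_{\mathrm{HS}}^2\ll_N\dim\tau\,(1+D(\pi'))^{-N}. \]
\end{proposition}

\begin{proof}
For $b\in C_c^\infty(\h)$ put $\hat b(Z)=\int b(H)e^{\langle Z,H\rangle}dH$. We use Arthur's multiplier theorem \cite[Theorem III.4.2]{Arthur}: if $b$ is $W$-invariant and $f_0\in C_c^\infty(G)$ is left and right $K$-finite, there is another such function whose Fourier transform is that of $f_0$ multiplied by the value of $\hat b$ at the infinitesimal character. The radius of its support is at most the sum of the radii for $f_0$ and $b$.

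Fix a dominant $Y$ such that $\langle v,Y\rangle\geq2|v|$ on the cone spanned by the positive roots. Fix $b\in C_c^\infty(\h)$ of integral one, supported in the unit ball centered at $Y$. Suppose that $\tau$ occurs in $\pi'$, and let $Z=w\Lambda'-\Lambda$. By \eqref{vogan} and Lemma \ref{mult}(a), applied to the fundamental coweights, $-\re Z$ lies within $O(1)$ of that cone. Therefore
\begin{equation}\label{pw}
\hat b(Z)\ll_N(1+|Z|)^{-N}e^{\langle\re Z,Y\rangle+|\re Z|}\ll_N(1+|Z|)^{-N}.
\end{equation}

For $1\leq n\leq|W|$, put $H_n(\Lambda')=\sum_{w\in W}\hat b(w\Lambda'-\Lambda)^n$. This is the transform of a $W$-invariant function supported in a fixed ball. The numbers $H_n(\Lambda)$ are the power sums of $|W|$ complex numbers, one of which is $1$. By Newton's identities, $|H_n(\Lambda)|\gg1$ for some $n$, which we now fix.

Take a smooth probability density on $G$ that is invariant under $K$-conjugation, and let $f_0$ be its convolution with the idempotent attached to $\tau$. If the density is supported close enough to $1$, then $f_0$ acts on $\pi(\tau)$ by a scalar of modulus at least $1/2$. We also have $\|\pi'(f_0)\|_{\mathrm{HS}}^2\leq m\dim\tau$. Apply the multiplier $H_n$ to $f_0$, and rescale by a bounded factor so that $\pi(f)=P_\tau$. The estimate follows from \eqref{pw} and Lemma \ref{mult}(b), because $|\lambda^+-\mu^+|\ll1+D(\pi')$.
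\end{proof}

Since $\beta(\Lambda')\ll\beta(\Lambda)(1+D(\pi'))^C$, the description of the Plancherel measure gives
\begin{equation}\label{tail}
\int_{D(\pi')\geq r}\|\pi'(f)\|_{\mathrm{HS}}^2\,d\pi'\ll_N B\,(1+r)^{-N}\qquad(r\geq0).
\end{equation}
In particular the kernel $\psi=f*f^*$ satisfies $|\psi|\leq\|f\|_2^2\ll B$.

\section{Decay of the kernel}\label{sec:decay}

From now on we fix a noncompact simple ideal $\g_1=\ka_1\oplus\pe_1$ of $\g$, with corresponding connected groups $G_1\supset K_1$. A subscript $1$ denotes the component in this ideal, and we put
\[ T=1+|\Lambda_1|. \]
Let $\Delta=-\sum X_i^2$, where $(X_i)$ is an orthonormal basis of $\g_1$ for the inner product given by the Killing form and the Cartan involution. For a unitary representation $\varpi$ of $G_1$ and $g\in G_1$, put
\[ A_g=\int_{K_1}\varpi(kgk^{-1})\,dk. \]

We shall use a standard sublevel estimate. If $J\neq0$ varies in a fixed finite-dimensional space of real analytic functions on a compact connected manifold, then
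\begin{equation}\label{sublevel}
\vol\{|J|\leq\varepsilon\sup|J|\}\ll\varepsilon^c.
\end{equation}
Indeed, the orders of vanishing are bounded by compactness, and van der Corput's sublevel lemma applies.

\begin{lemma}\label{smooth}
Let $v$ be a smooth unit vector with $\Delta v=\mathcal Ev$ and $\mathcal E\geq1$. For $g$ in a fixed compact set,
\[ \|A_gv\|\ll\dist(g,K_1)^{-C}\mathcal E^{-c}, \]
uniformly in $\varpi$ and $v$.
\end{lemma}

\begin{proof}
Let $n=\dim\g_1$, and define $\Pi_g:K_1^{2n}\to G_1$ by
\[ \Pi_g(k)=\prod_{i=1}^n k_{2i-1}g^{-1}k_{2i-1}^{-1}\,k_{2i}\,g\,k_{2i}^{-1}. \]
With $\varphi(x)=\langle\varpi(x)v,v\rangle$, Jensen's inequality gives
\begin{equation}\label{jensen}
\|A_gv\|^{2n}\leq\langle(A_g^*A_g)^nv,v\rangle=\int\varphi(\Pi_g(k))\,dk.
\end{equation}
Let $\mathsf M$ be the matrix of $d\Pi_g$ in left-invariant frames, and put $J(g,k)=\det(\mathsf M\mathsf M^t)$. This is a polynomial in the entries of $\Ad g^{\pm1}$ and of the $\Ad k_i$.

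We claim that $J(g,\cdot)\neq0$ when $g\notin K_1$. In the complex adjoint group, the elements $kg^{-1}k^{-1}k'gk'^{-1}$ with $k,k'\in K_{1,\C}$ form an irreducible symmetric set containing $1$. Their $n$-fold products are therefore dense in an algebraic subgroup, defined over $\R$. Its real Lie algebra $\mathfrak z$ is normalized by $\ka_1$ and contains $(1-\Ad g^{-1})\ka_1$. Since $g$ does not normalize $\ka_1$, we have $\mathfrak z\not\subset\ka_1$. Now $\ka_1$ is a maximal subalgebra of $\g_1$, so $\ka_1+\mathfrak z=\g_1$. Thus $\mathfrak z$ is an ideal, and $\mathfrak z=\g_1$. So $\Pi_g$ is generically submersive, as claimed.

The {\L}ojasiewicz inequality for $g\mapsto\int J(g,k)\,dk$ now gives $\sup_kJ(g,k)\gg\dist(g,K_1)^C$. By \eqref{sublevel}, the set where $J\leq2\varepsilon$ has measure $O(\varepsilon^c\dist(g,K_1)^{-C})$.

Elsewhere we integrate by parts. The vector fields $Y_i=\mathsf M^t\operatorname{adj}(\mathsf M\mathsf M^t)X_i$ on $K_1^{2n}$ are bounded in $C^1$, and $d\Pi_g(Y_i)=JX_i$. We have $\varphi=-\mathcal E^{-1}\sum X_i(X_i\varphi)$ and $|X_i\varphi|\leq\mathcal E^{1/2}$. Let $\chi$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $\varepsilon\leq1$,
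\[ \int\chi(J/\varepsilon)\,\varphi\circ\Pi_g=-\frac1{\mathcal E}\sum_i\int\frac{\chi(J/\varepsilon)}J\,Y_i\big((X_i\varphi)\circ\Pi_g\big)\ll\varepsilon^{-2}\mathcal E^{-1/2}. \]
Take $\varepsilon=\mathcal E^{-1/8}$ and insert both estimates in \eqref{jensen}.
\end{proof}

For $g\in G$, write $g=g_1g'$ with $g_1\in G_1$ and $g'$ in the product of the other simple factors.

\begin{proposition}\label{decay}
We have $\psi(g)\ll B\,\dist(g_1,K_1)^{-C}\,T^{-c}$.
\end{proposition}

\begin{proof}
We may assume that $T$ is large. Since $\psi$ is invariant under $K$-conjugation, Fourier inversion gives
\begin{equation}\label{inversion}
|\psi(g)|\leq\int\|\pi'(f)\|_{\mathrm{HS}}^2\,\|A_{g_1}P_\tau\|\,d\pi',
\end{equation}
where $A_{g_1}$ acts in $\pi'$. By \eqref{tail}, we need only consider those $\pi'$ that contain $\tau$ and satisfy $D(\pi')\leq T/2$. For them, $|\Lambda_1'|\asymp T$.

In terms of Casimir elements, $\Delta=2\Omega_{K_1}-\Omega_{G_1}$. So $\Delta$ acts on $\pi'(\tau)$ by a scalar
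\[ \mathcal E=2|\mu_1|^2-|\lambda_1|^2+|\nu_1|^2+O(1+|\mu_1|). \]
Lemma \ref{mult}(a) with $Y=\lambda_1^+$ gives $|\lambda_1|\leq|\mu_1|+O(1)$, and \eqref{vogan} gives $|\mu_1|\ll T$. Thus $\mathcal E\asymp T^2$, and Lemma \ref{smooth} applies.
\end{proof}

\section{The power saving for quasi-split groups}\label{sec:main}

\subsection{Hecke representations and reproducing weights}

Fix a finite set $S$ of primes and an open compact subgroup $K_f=K_S\prod_{p\notin S}K_p$ of $\bG(\A_f)$, where $K_p=\bG(\Z_p)$ for a reductive model over $\Z[1/S]$. Give $K_f$ volume one. By a \emph{Hecke representation} we mean an irreducible closed $G$-stable subspace
\[ \pi\subset L^2\big(\bG(\Q)\backslash\bG(\A)/K_f\big) \]
on which the spherical Hecke algebra at every $p\notin S$ acts by scalars. We define $\Phi$ and $B$ as in the Introduction.

Fix a compact set $\Omega\subset\bG(\A)$, and let $x\in\Omega$. Implied constants may now depend on $K_f$, $S$ and $\Omega$. Enlarging $S$, we may assume that $x_p=1$ for $p\notin S$. Let $\mathcal Z$ be the restricted product of the sets $\bG(\Q_p)/K_p$ for $p\notin S$, with base point $o$. We regard each factor as a subset of $\mathcal Z$. The group $\Gamma=\bG(\Q)\cap x_SK_Sx_S^{-1}$ acts on $\mathcal Z$.

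Call a finitely supported function $w$ on $\mathcal Z$ \emph{reproducing} if $\sum_zw(z)\phi(xz)=\phi(x)$ for every $\phi\in\pi(\tau)$. For such a $w$, extend $f$ by zero to $\bG(\R)$ and put $\mathcal F=f\otimes1_{K_S}\otimes w$. Then $\phi(x)$ is the integral of $\phi$ against $\sum_{\gamma\in\bG(\Q)}\mathcal F(x^{-1}\gamma\,\cdot)$. Bessel's inequality and unfolding give
\begin{equation}\label{bessel}
\Phi(x)^2\leq\sum_{\gamma\in\Gamma}|\psi(x_\infty^{-1}\gamma x_\infty)|\sum_{z\in\mathcal Z}|w(z)w(\gamma z)|.
\end{equation}
The stabilizer of $o$ in $\Gamma$ has $O(1)$ elements in any fixed compact subset of $\bG(\R)$. Taking $w=1_{\{o\}}$ therefore proves the local bound \eqref{local}.

\subsection{Hecke operators at split primes}

Let $\aG\subset\mathrm{GL}(\g)$ be the adjoint group. Let $\theta$ be the involution equal to the Cartan involution on $\g_1$ and to the identity on the other simple ideals. Let $\bH$ be the identity component of its fixed group in $\aG$. Choose a maximal torus $\bT_H$ of $\bH$. Its centralizer $\bT'$ is a maximal torus of $\aG$.

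Choose a nontrivial cocharacter $a$ of $\bG$ with differential in $\pe_{1,\C}$. Choose a maximal torus $\bT$ containing it, and a positive system for which $a$ is dominant. We keep the notation $W$, $\rho$ for $\bT$. Let $\bP$ be the parabolic subgroup whose roots satisfy $\langle\alpha,a\rangle\leq0$, and let $\bP^-$ be its opposite. In $\aG$, the involution $\theta$ inverts $a$ and exchanges $\bP$ and $\bP^-$.

We take all these objects defined, and the tori split, over a Galois number field $E$. Let $L$ be a large parameter and $\mathcal P$ the set of primes in $[L,2L]$ that split completely in $E$. Then $|\mathcal P|\gg L/\log L$. For each $p\in\mathcal P$, fix an embedding $E\to\Q_p$. Since $L$ is large, all our objects have good reduction at $p$.

For a dominant cocharacter $\omega$ of $\bT$, the sphere $S_{p,\omega}=K_p\omega(p)K_p/K_p$ has $\asymp p^{2\langle\rho,\omega\rangle}$ points. Put $e_\omega=p^{-\langle\rho,\omega\rangle}1_{K_p\omega(p)K_p}$. The Satake isomorphism identifies the spherical Hecke algebra with $\C[X_*(\bT)]^W$. By Macdonald's formula, the $e_\omega$ are unitriangular combinations of $W$-orbit sums, with coefficients bounded uniformly in $p$ (see \cite{HKP}). Define Hecke operators $h_1,\dots,h_n$ by
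\begin{equation}\label{poly}
\prod_{b\in Wa}(1-b^{-1}X)=1-\sum_{j=1}^nh_jX^j,
\end{equation}
and let $t_{p,j}$ be the eigenvalue of $h_j$ on $\pi$. Unitriangularity gives the following:
\begin{equation}\label{bounded}
h_j\ \text{and}\ |h_j|*|h_j|^*\ \text{are of the form}\ \sum_{\omega\in\mathcal N}O(1)\,e_\omega.
\end{equation}
Here $\mathcal N$ is a finite set of dominant cocharacters with differentials in $\g_{1,\C}$, independent of $p$. We include $a^0,a,\dots,a^n$ in $\mathcal N$.

\subsection{The elements that almost fix $x$}

Our weights will be supported in $\mathcal S=\bigcup_{p\in\mathcal P,\,\omega\in\mathcal N}S_{p,\omega}$. So only those $\gamma$ with $x_\infty^{-1}\gamma x_\infty\in\operatorname{supp}\psi$ and $\gamma\mathcal S\cap\mathcal S\neq\emptyset$ matter in \eqref{bessel}. In a faithful rational representation, such a $\gamma$ has bounded entries, and their denominators divide a fixed integer times $(pp')^C$ for some $p,p'\in\mathcal P$. There are therefore $O(L^C)$ of them.

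Let $\e\subset\End(\g)$ be the commutant of $\theta$. Let $\mathcal R$ be the set of these $\gamma$ for which
\[ \dist\big(\Ad(x_\infty^{-1}\gamma x_\infty),\e\big)\leq L^{-C_0}, \]
where the constant $C_0$ is fixed by the next lemma. On the support of $\psi$ we have $\dist(\Ad g,\e)\ll\dist(g_1,K_1)$. So \eqref{bessel} and Proposition \ref{decay} give, for every reproducing $w$ supported in $\mathcal S$,
\begin{equation}\label{amplified}
\frac{\Phi(x)^2}B\ll\sum_{\gamma\in\mathcal R}\sum_z|w(z)w(\gamma z)|+L^CT^{-c}\|w\|_2^2.
\end{equation}

\begin{lemma}\label{dioph}
Suppose that $C_0$ is large enough in terms of $\bG$, and that $L$ is large. For all but $O(1)$ primes $p\in\mathcal P$, there are a finite unramified extension $F/\Q_p$ and an element $y\in\aG(\cO_F)$ such that $y^{-1}\Ad(\gamma)y\in\e_F$ for every $\gamma\in\mathcal R$.
\end{lemma}

\begin{proof}
The condition is linear in $\Ad(\gamma)$. So we may replace $\Ad(\mathcal R)$ by a tuple $\mathbf t$ of $m=\dim\End(\g)$ of its elements with the same span. This is a rational point of height $O(L^C)$.

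Let $\Sigma$ be the set of points $(r,us_1u^{-1},\dots,us_mu^{-1})$, where $u\in\aG(\R)$ and $s_i\in\e$ all have norm at most $r$. It is closed and semialgebraic over $\overline\Q\cap\R$. By the finiteness theorem \cite[Theorem 2.7.2]{BCR}, it is a finite union of sets $\{Q_1\geq0,\dots,Q_l\geq0\}$, where the $Q_i$ are polynomials with real algebraic coefficients.

For a fixed integer $r$ depending on $\Omega$, the point $(r,\mathbf t)$ is within $O(L^{-C_0})$ of $\Sigma$. So for one of these systems, $Q_i(r,\mathbf t)\geq-O(L^{-C_0})$ for all $i$. By Liouville's inequality, each $Q_i(r,\mathbf t)$ is either zero or $\gg L^{-C}$ in modulus, with $C$ independent of $C_0$. If $C_0>C$, it follows that $(r,\mathbf t)\in\Sigma$.

Thus $\mathbf t$ lies in the image of the conjugation morphism $\aG\times\e^m\to\End(\g)^m$, which is defined over $E$. By Chevalley's theorem and noetherian induction, this image is a finite union of varieties $V$ of the following kind: $V$ is the locus $Q\neq0$ in a closed subvariety, and it has a finite \'etale cover $V'\to V$ that lifts to $\aG\times\e^m$. These data are fixed, and they spread out over $\cO_E$ away from finitely many primes.

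Take $V$ containing $\mathbf t$. Since $\mathbf t$ and $Q(\mathbf t)$ have height $O(L^C)$, we have $\mathbf t\in V(\Z_p)$ for all but $O(1)$ primes $p\in\mathcal P$. For these primes, $\mathbf t$ lifts to $V'(\cO_F)$ for some finite unramified $F$, and this provides $y$.
\end{proof}

We call these primes \emph{good}. For a good prime $p$, we view $\bG(\Q_p)/K_p$ as a set of vertices in the Bruhat--Tits building of $\aG$ over $F$. The map
\[ \theta'(z)=y\,\theta(y^{-1}z) \]
is an isometric involution of this building. It fixes $o$ and commutes with every $\gamma\in\mathcal R$.

\subsection{Two lemmas in the building}

We shall use twice the fact that a variety over $\overline\F_p$ of dimension $d$ and bounded degree contains $O(p^d)$ points with coordinates in $\F_p$.

\begin{lemma}\label{weights}
For every good prime $p$ there is a reproducing weight $w_p$, supported in $\bigcup_{j=1}^nS_{p,a^j}$, such that
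\begin{enumerate}[(a)]
\item $\|w_p\|_2\ll\max_j|t_{p,j}|$;
\item for each $z$ in the support, $\theta'z\neq z$ and $o$ is the midpoint of the segment $[z,\theta'z]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I\subset K_p$ be the Iwahori subgroup attached to a Borel subgroup between $\bT$ and $\bP$. Put $q=p^{2\langle\rho,a\rangle}$. In the Iwahori--Hecke algebra, with $\vol I=1$, let $\Theta=q^{-1/2}1_{Ia(p)I}$. Then $\Theta^j=q^{-j/2}1_{Ia(p)^jI}$.

In Bernstein's presentation, $\Theta$ is the element $a$ of a commutative subalgebra $\C[X_*(\bT)]$. The $W$-invariants of this subalgebra are central, and they act on $K_p$-fixed vectors through the Satake isomorphism \cite{HKP}. Since $\Theta$ is a root of \eqref{poly}, we have $\phi=\sum_jt_{p,j}\Theta^j\phi$ for $\phi\in\pi(\tau)$. Evaluate this at $xk$, and average over $k$ in a nonempty right $I$-invariant set $\mathcal K\subset K_p$:
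\begin{equation}\label{reproduce}
\phi(x)=\sum_{j=1}^nt_{p,j}\,q^{j/2}\,\frac1{\vol\mathcal K}\int_{\mathcal K}\phi\big(xk\,a(p)^j\big)\,dk.
\end{equation}
This defines a reproducing weight $w_p$.

We take for $\mathcal K$ the set of $k$ such that, with $h=k^{-1}y\in\aG(\cO_F)$, the reduction of $h\,\theta(h)^{-1}$ lies in the big cell $\bP\bP^-$. This set is right $I$-invariant because $\theta\bP=\bP^-$. The condition on $h$ defines a fixed open subset of $\aG$, which contains $1$. So the excluded $k$ reduce into a proper subvariety of bounded degree, and $\mathcal K$ has proportion $1-O(1/p)$ in $K_p$. The $j$-th average in \eqref{reproduce} is therefore given by a probability measure on $S_{p,a^j}$ with values $O(q^{-j})$. Its $\ell^2$-norm is $O(q^{-j/2})$, which proves (a).

For (b), let $k\in\mathcal K$ and write $h\,\theta(h)^{-1}=uu^-$ with $u\in\bP(\cO_F)$ and $u^-\in\bP^-(\cO_F)$. For $j\geq1$, the element $u$ fixes $a(p)^jo$ and $u^-$ fixes $a(p)^{-j}o$. Hence the point $z=k\,a(p)^jo$ satisfies
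\[ z=ku\,a(p)^jo,\qquad\theta'z=k\,h\,\theta(h)^{-1}a(p)^{-j}o=ku\,a(p)^{-j}o. \]
These two points are distinct, and their midpoint is $ku\,o=o$.
\end{proof}

The next lemma is the only place where we need $\g_1$ to be quasi-split.

\begin{lemma}\label{count}
Suppose that $\g_1$ is quasi-split. For good $p$ and $\omega\in\mathcal N$, the involution $\theta'$ fixes $O(p^{\langle\rho,\omega\rangle})$ points of $S_{p,\omega}$.
\end{lemma}

\begin{proof}
Since $p$ is odd, the fixed set of $\theta$ is the building of $\bH$ over $F$ \cite[Theorem 1.9]{PY}. The points to be counted therefore lie in the sets $y\bH(\cO_F)\omega'(p)o$, where $\omega'$ runs through the finitely many cocharacters of $\bT_H$ conjugate to $\omega$. Fix one of them. For $l\geq0$, let $d_l$ be the dimension of the sum of the weight spaces of $\omega'$ in $\ka_{1,\C}$ of weight $>l$.

Let $K_p(l)$ be the principal congruence subgroup of level $p^l$. The $K_p(1)$-orbits in $S_{p,\omega}$ are the $\F_p$-points of a flag variety. Those that meet our set lie on the translate by $y$ of a fixed flag variety of $\bH$, of dimension $d_0$. There are $O(p^{d_0})$ of them.

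Now let $l\geq1$, and let $z=yh\,\omega'(p)o$ be a point of $S_{p,\omega}$ with $h\in\bH(\cO_F)$. The $K_p(l+1)$-orbits in $K_p(l)z$ form an $\F_p$-vector space, a quotient of $K_p(l)/K_p(l+1)$. After extension to the residue field of $F$, conjugation by $yh$ identifies this space with the quotient of the Lie algebra by the $\omega'$-weight spaces of weight $\leq l$, and identifies $\theta'$ with $\theta$. The orbits containing a $\theta'$-fixed point thus lie in a subspace of dimension $d_l$. So there are at most $p^{d_l}$ of them.

For $l$ larger than a fixed integer, the orbits are single points. The number of fixed points in our set is therefore $O(p^{\sum_ld_l})$. We may take $\omega'$ dominant for $\ka_1$. Then $\sum_ld_l=\langle2\rho_c,\omega'\rangle$, where $\rho_c$ is the half-sum of the positive roots of $\ka_1$. It remains to show that
\[ \langle2\rho_c,\omega'\rangle\leq\langle\rho,\omega\rangle. \]
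This inequality is due to Marshall \cite{Marshall}; we include a proof.

Because $\g_1$ is quasi-split, its fundamental Cartan subalgebra has a $\theta$-stable positive system with no compact imaginary simple root \cite[Proposition 6.24]{AV}. We may take it compatible with that of $\ka_1$. Let $\rho'$ be its half-sum. A simple coroot $\alpha^\vee$ of $\ka_1$ is either a non-simple positive coroot of $\g_1$, or a positive integer multiple of a sum of two positive coroots. Hence $\langle\rho',\alpha^\vee\rangle\geq2$, so $\rho'-2\rho_c$ is dominant for $\ka_1$. If $\omega'_z$ is the component of $\omega'$ in the center of $\ka_{1,\C}$, we obtain
\[ \langle\rho,\omega\rangle\geq\langle\rho',\omega'\rangle\geq\langle2\rho_c,\omega'\rangle+\langle\rho',\omega'_z\rangle. \]
Replacing $\omega'$ by the $\ka_1$-dominant conjugate of $-\omega'$ gives the same inequality between the outer terms, with the sign of the last term reversed. Adding the two proves the claim.
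\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $\bG$ be a connected semisimple group over $\Q$. There is $\delta>0$, depending only on $\bG$, with the following property. Let $\pi$ be a Hecke representation with infinitesimal character $\Lambda$, let $\tau$ be a lowest $K$-type of $\pi$, and let $\Omega\subset\bG(\A)$ be compact.
\begin{enumerate}[(a)]
\item For every quasi-split simple ideal $\g_1$ of $\g$,
\begin{equation}\label{result}
\sup_\Omega\Phi\ll\big(\dim\tau\cdot\beta(\Lambda)\big)^{1/2}(1+|\Lambda_1|)^{-\delta}.
\end{equation}
\item If $\bG$ is quasi-split over $\R$, then \eqref{result} holds with $\Lambda$ in place of $\Lambda_1$.
\end{enumerate}
The implied constants depend only on $\bG$, $K_f$, $S$ and $\Omega$.
\end{theorem}

\begin{proof}
Part (b) follows from (a) by choosing the ideal on which $\Lambda$ is largest. For (a), the local bound allows us to assume that $T$ is large. We shall find a reproducing weight $w$, supported in $\mathcal S$, such that
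\begin{equation}\label{want}
\|w\|_2^2\ll L^{-1/3}\qquad\text{and}\qquad\sum_{\gamma\in\mathcal R}\sum_z|w(z)w(\gamma z)|\ll L^{-1/3}.
\end{equation}
The theorem then follows from \eqref{amplified} on taking for $L$ a small power of $T$.

Suppose first that $|t_{p,j}|\leq L^{1/4}$ for all good $p$ and all $j$. Let $w$ be the average of the weights $w_p$ of Lemma \ref{weights} over the good primes. Their supports are disjoint, so $\|w\|_2^2\ll L^{-1/2}\log L$.

Let $\gamma\in\mathcal R$ send a point $z\in\operatorname{supp}w_p$ into $\operatorname{supp}w_{p'}$. If $p'\neq p$, then $\gamma z=o$ in the building at $p$. This is impossible, because $\theta'$ commutes with $\gamma$, fixes $o$ and moves $z$. So $p'=p$, and $\gamma$ fixes $o$ at every other prime outside $S$. At $p$, it sends $[z,\theta'z]$ to $[\gamma z,\theta'\gamma z]$. Both segments have midpoint $o$, so $\gamma$ fixes $o$ at $p$ as well. There are $O(1)$ such $\gamma$, and each contributes at most $\|w\|_2^2$. This proves \eqref{want} in the first case.

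Suppose next that $|t_{p,j}|>L^{1/4}$ for some good $p$ and some $j$. Take $w=h_j/t_{p,j}$, viewed as a function on $\bG(\Q_p)/K_p$. It is reproducing, and $\|w\|_2^2\ll L^{-1/2}$ by \eqref{bounded}.

An element $\gamma\in\mathcal R$ contributes to \eqref{want} only if it fixes $o$ away from $p$. Its contribution is then $|t_{p,j}|^{-2}(|h_j|*|h_j|^*)(\gamma)$. The point $\gamma o$ is fixed by $\theta'$, and it determines $\gamma\in\mathcal R$ up to $O(1)$ choices. By \eqref{bounded} and Lemma \ref{count}, the sum in \eqref{want} is
\[ \ll L^{-1/2}\sum_{\omega\in\mathcal N}p^{-\langle\rho,\omega\rangle}\,\#\{z\in S_{p,\omega}:\theta'z=z\}\ll L^{-1/2}.\qedhere \]
\end{proof}

\begin{remark}
By \eqref{vogan} we have $B\ll(1+|\Lambda|)^C$, so part (b) gives $\Phi\ll B^{1/2-\delta}$ for a smaller $\delta$. An irreducible representation of the possibly disconnected group $\bG(\R)$ splits into $O(1)$ irreducible representations of $G$, and a lowest $K$-type splits into lowest $K$-types of these. The theorem therefore holds for $\bG(\R)$ too. Groups over number fields are covered by restriction of scalars.
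\end{remark}

\section{Extension to the other real forms}\label{sec:ext}

We now let $\g_1$ be any noncompact simple ideal of $\g$.

\begin{theorem}
The bound \eqref{result} holds in each of the following cases.
\begin{enumerate}[(a)]
\item The Satake parameters of $\pi$ at the primes $p\notin S$ are tempered.
\item The projection of the highest weight $\mu$ to each simple ideal of $\ka_1$ has norm at least $\epsilon|\Lambda_1|$. Here $\epsilon>0$ is fixed, and the implied constant may depend on it.
\end{enumerate}
\end{theorem}

By \eqref{vogan}, case (b) includes the discrete series and the cohomological representations whose infinitesimal characters stay in a closed cone of regular directions.

\begin{proof}
In case (a), the eigenvalues $t_{p,j}$ are bounded. So only the first case occurs in the proof of Theorem \ref{main}, and it does not use Lemma \ref{count}.

In case (b), let $\e'\subset\e$ be the commutant of $\theta$ and $\operatorname{ad}\ka_1$, and put $d(g)=\dist(\Ad g,\e')$. We claim that
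\begin{equation}\label{better}
\psi(g)\ll B\,d(g)^{-C}T^{-c}.
\end{equation}
Granting this, we may use $\e'$ in place of $\e$ in the definition of $\mathcal R$, in \eqref{amplified} and in Lemma \ref{dioph}, with the same proofs. For $\gamma\in\mathcal R$, the $\g_1$-component of $y^{-1}\Ad(\gamma)y$ then centralizes $\ka_1$, so it lies in the torus $\bT'$. The points $\gamma o$ that belong to $S_{p,\omega}$ thus lie in a single apartment through $o$, and there are $O(1)$ of them. This replaces Lemma \ref{count}, and the proof of Theorem \ref{main} applies.

To prove \eqref{better}, write $g_1=k_0\exp X$ with $k_0\in K_1$ and $X\in\pe_1$. Fix a small $\kappa>0$. If $|X|\geq T^{-\kappa}$, the claim follows from Proposition \ref{decay}. If $d(g)\ll T^{-\kappa}$, it follows from $\psi\ll B$. In the remaining case $|X|<T^{-\kappa}$, and the operator $\Ad k_0-1$ has norm $\gg d(g)$ on $\ka_1$.

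We estimate $\|A_{g_1}P_\tau\|$ in \eqref{inversion}, for the same $\pi'$ as before. Since $A_{g_1}$ commutes with $K_1$, it suffices to bound $\langle A_{g_1}v,v'\rangle$ for unit $K_1$-highest weight vectors $v,v'\in\pi'(\tau)$. Put $v_k=\pi'(k)v$ and $v'_k=\pi'(k)v'$ for $k\in K_1$.

A fixed lowering operator sends $v$ to a vector of norm $O(T^{1/2})$. So a unit vector $Y\in\ka_1$ acts on $v_k$ and $v'_k$ by the scalar $\langle\Ad(k)\mu_1,Y\rangle$, up to an error of norm $O(T^{1/2})$. We also have $\Ad(g_1^{-1})Y=\Ad(k_0^{-1})Y+O(|X|)$ and $\mathcal E\asymp T^2$. Hence $Y$ acts on $\pi'(g_1)v_k$ by $\langle\Ad(k_0k)\mu_1,Y\rangle$, up to an error $O(T^{1-\kappa})$. Since $Y$ is skew-adjoint,
\[ |\langle\pi'(g_1)v_k,v'_k\rangle|\cdot\big|(\Ad k_0-1)\Ad(k)\mu_1\big|\ll T^{1-\kappa}. \]
By Schur orthogonality and the hypothesis on $\mu$, the mean square of the second factor over $K_1$ is $\gg T^2d(g)^2$. Apply \eqref{sublevel} to its square and integrate over $k$:
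\[ \langle A_{g_1}v,v'\rangle\ll\varepsilon^c+\varepsilon^{-1/2}T^{-\kappa}d(g)^{-1}. \]
The choice $\varepsilon=T^{-\kappa}$ proves \eqref{better}.
\end{proof}

\end{document}
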